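# Quasiconformal rigidity of H-type groups and quasi-isometries of Damek–Ricci spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Regularity Conjecture of Kleiner, Müller and Xie for all H-type groups with centre of dimension at least three. Quasiconformal maps between open subsets are real analytic, and globally defined ones are affine. This follows from a Liouville theorem for Sobolev maps that assumes neither injectivity nor bounded distortion. We then determine the quasi-isometry group of every non-symmetric Damek–Ricci space, and so prove the pointed sphere conjecture for these spaces.

## 1. Introduction

An *H-type algebra* is a two-step nilpotent Lie algebra $\mathfrak n=\mathfrak v\oplus\mathfrak z$ with centre $\mathfrak z$ and Euclidean structures on $\mathfrak v$ and $\mathfrak z$ such that
$$\langle J_zX,Y\rangle=\langle z,[X,Y]\rangle,\qquad J_z^2=-\langle z,z\rangle\,\mathrm{Id}.$$
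Put $n=\dim\mathfrak v$, $m=\dim\mathfrak z$ and $Q=n+2m$. The group $N$ is $\mathfrak n$ with product $xy=x+y+\frac12[x,y]$. It has identity $e$, dilations $\delta_r$ and Carnot–Carathéodory metric $d$.

A smooth map is *contact* if it preserves the left-invariant distribution $\mathfrak v$. A map is *affine* if it is a graded automorphism followed by a left translation. Let $\operatorname{Aut}_{gr}(N)$ be the group of graded automorphisms, and $\operatorname{Aut}^0$ the subgroup acting trivially on $\mathfrak z$.

If the Clifford module $\mathfrak v$ has $k$ irreducible summands, then $\operatorname{Aut}^0$ is as follows ([Sa], [FM, Table 3]). When there are two irreducible modules, $k_\pm$ are their multiplicities.

| $m \bmod 8$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 0 |
|---|---|---|---|---|---|---|---|---|
| $\operatorname{Aut}^0$ | $Sp(2k,\mathbb R)$ | $Sp(2k,\mathbb C)$ | $Sp(k_+,k_-)$ | $GL(k,\mathbb H)$ | $O^*(2k)$ | $O(k,\mathbb C)$ | $O(k_+,k_-)$ | $GL(k,\mathbb R)$ |

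The *quaternionic Heisenberg groups* are those with $m=3$ and $k_+k_-=0$. The *Damek–Ricci space* of $N$ is the extension $S=N\rtimes\mathbb R$ by dilations, with its standard left-invariant metric. It is symmetric exactly when $m=1$, or $N$ is quaternionic Heisenberg, or $(n,m)=(8,7)$ [CDKR].

### Previous results

A Carnot group is *rigid* if its smooth local contact embeddings form a finite-dimensional family. Reimann [Re] proved that H-type groups with $m\ge3$ are rigid. Quasiconformal maps are not a priori smooth, and there are three conjectures about them.

* **Regularity Conjecture** ([KMX1]; compare [OW]). Quasiconformal maps between open subsets of a rigid Carnot group are smooth.
* **Xie's conjecture** (see [KMX1]). Outside Euclidean and real Heisenberg groups, quasiconformal maps are locally bi-Lipschitz, and global ones are bi-Lipschitz.
* **Pointed sphere conjecture** (Cornulier [Co]). If a negatively curved homogeneous space is not quasi-isometric to a symmetric space, then its quasi-isometries fix the distinguished boundary point.

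Pansu [Pa] proved rigidity for the quaternionic and octonionic hyperbolic spaces. The Regularity Conjecture holds when all graded automorphisms are conformal, by Capogna and Cowling [CC]. For H-type groups this condition means that $\operatorname{Aut}^0$ is compact. By the table, it covers only isotypic modules with $m\equiv3\pmod4$ and irreducible modules with $m\equiv5,6\pmod8$.

Kleiner, Müller and Xie treated products and the complex Heisenberg groups, which are the case $m=2$ [KMX1]. They also treated groups of unipotent triangular matrices [KMX3], at most one of which is H-type with $m\ge3$, and proved Xie's conjecture for non-rigid groups [KMX2]. For general rigid groups, smoothness is known for contact diffeomorphisms already assumed to be $C^2$ [OW] or $C^1$ [Le], and smooth global quasiconformal maps are affine [CO].

The pointed sphere conjecture is known for spaces not of Carnot type [Ca], and when the graded automorphisms act reducibly on the first layer [LX]. Neither result applies to Damek–Ricci spaces.

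### New results

Say that $N$, with $m\geq3$, has *parabolic type* if $m=3$, $m=4$, $(n,m)=(8,7)$ or $(n,m)=(16,8)$. Such a group is the open Bruhat cell in a flag manifold of, respectively,
$$\mathfrak{sp}(k_++1,k_-+1),\qquad \mathfrak{sl}(k+2,\mathbb H),\qquad \mathfrak f_{4(-20)},\qquad \mathfrak e_{6(-26)}.\tag{1}$$
A *Möbius transformation* is a transformation of this flag manifold induced by an automorphism of the simple Lie algebra.

**Theorem A.** *Let $N$ be an H-type group with $m\ge3$ that is not quaternionic Heisenberg. Let $U\subset N$ be open and connected, and let $f\in W^{1,p}_{loc}(U,N)$ with $p>Q$. Then one of the following holds.*

1. *The Pansu differential of $f$ vanishes on $\mathfrak z$ almost everywhere.*
2. *The map $f$ is the restriction of an affine map or, if $N$ has parabolic type, of a Möbius transformation.*

*In case 2, if $U=N$ then $f$ is affine.*

Case 1 cannot be omitted, since it contains all Lipschitz maps into a horizontal line.

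**Corollary B.** *Let $N$ be any H-type group with $m\ge3$. Every quasiconformal homeomorphism between open subsets of $N$ is real analytic, and every quasiconformal homeomorphism $N\to N$ is affine. Thus the Regularity Conjecture and Xie's conjecture hold for $N$.*

**Theorem C.** *Let $S=N\rtimes\mathbb R$ be a non-symmetric Damek–Ricci space. Every quasi-isometry of $S$ fixes the distinguished boundary point, and lies at bounded distance from $(x,r)\mapsto(f(x),r)$ for a unique affine map $f$ of $N$. Hence*
$$\operatorname{QI}(S)\cong N\rtimes\operatorname{Aut}_{gr}(N).$$

To my knowledge, these statements were open outside the cases listed above. I make no claim about the three conjectures for other groups.

### Method

The starting point is the description of automorphisms used by Furutani and Markina [FM, §§3.2–3.3], following Saal [Sa]. A graded automorphism is the product of a conformal part, visible on the centre, and an element of $\operatorname{Aut}^0$. The second factor commutes with the even Clifford algebra, so it is linear for the complex structures $J_aJ_b$.

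We apply this to the Pansu differential at each point. First we show that a tensor built from the conformal part satisfies a *linear* hypoelliptic equation. Once the conformal part is smooth, the commutation relation becomes a Cauchy–Riemann system with smooth coefficients. This removes the need for compactness of $\operatorname{Aut}^0$.

The first step uses the pullback theorem of [KMX1]. The idea of linearizing a conformality condition by means of differential forms goes back to Donaldson–Sullivan [DS] and Iwaniec–Martin [IM].

## 2. Preliminaries

Until the proof of Corollary B, $N$ is as in Theorem A. The operators $J_z$ make $\mathfrak v$ a quaternionic vector space, so $n=4s$ for an integer $s\geq1$.

Fix orthonormal bases $X_i$ of $\mathfrak v$ and $e_a$ of $\mathfrak z$. Put $J_a=J_{e_a}$, and write $X_i,Z_a$ for the corresponding left-invariant fields. Set
$$\nabla h=\sum_i(X_ih)X_i,\qquad \operatorname{div}\sum_ih_iX_i=\sum_iX_ih_i,\qquad \Delta=\sum_iX_i^2 .$$
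Inner products are extended complex *bilinearly*.

### Graded endomorphisms

A graded endomorphism is a pair $(A,C)\in\operatorname{End}\mathfrak v\times\operatorname{End}\mathfrak z$ with $[AX,AY]=C[X,Y]$. Equivalently,
$$A^TJ_zA=J_{C^Tz}.\tag{2}$$

**Lemma 1** (compare [Sa], [FM]). *Either $C=0$, or $(A,C)$ is an automorphism. In the second case $C=\lambda^2R$ with $\lambda>0$ and $R\in O(\mathfrak z)$, we have $|\det A|=\lambda^n$, and*
$$AJ_zJ_w=J_{Rz}J_{Rw}A.\tag{3}$$
*The group $\operatorname{Aut}_{gr}(N)$ is closed under transposition.*

*Proof.* If $AX=0$ with $X\ne0$, then $C$ vanishes on $[X,\mathfrak v]=\mathfrak z$.

If $A$ is invertible, taking determinants in (2) gives $|C^Tz|^n=(\det A)^2|z|^n$. Thus $C=\lambda^2R$ as stated, and $A^TJ_{Rz}A=\lambda^2J_z$. For $z\ne0$ we obtain $J_z^{-1}J_w=A^{-1}J_{Rz}^{-1}J_{Rw}A$, which is (3).

Finally, inverting (2) gives $A^{-1}J_z(A^{-1})^T=J_{C^{-1}z}$. So the inverse transpose of an automorphism is an automorphism. ∎

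### Three hypoelliptic operators

If $B\in\operatorname{End}\mathfrak v$ is skew-symmetric, then
$$\operatorname{div}(B\nabla h)=\tfrac12\sum_{i,j} B_{ij}[X_i,X_j]h=\tfrac12\sum_c\operatorname{tr}(BJ_c)Z_ch.$$
The trace of $J_aJ_bJ_c$ vanishes if two indices coincide. It also vanishes for distinct indices when $m\geq4$, as one sees by conjugating with a fourth generator. Put $\gamma=\frac12\operatorname{tr}(J_1J_2J_3)$. For $a\neq b$ we get
$$\operatorname{div}(J_aJ_b\nabla h)=\begin{cases}0,&m\ge4,\\ \gamma\sum_c\epsilon_{abc}Z_ch,&m=3.\end{cases}\tag{4}$$
If $m\ge4$, then $\gamma=0$. If $m=3$, then $J_1J_2J_3$ is a symmetric involution, equal to $\pm\mathrm{Id}$ only for the quaternionic Heisenberg groups. So under our hypothesis $|\gamma|<n/2$. Define
$$L_0=\Delta\Big(\Delta^2+\gamma^2\sum_cZ_c^2\Big),\qquad L_\pm=\Delta\pm i\gamma Z_3 .$$

Let $\pi$ be a nontrivial irreducible unitary representation of $N$. If $\pi$ is a character, then $\pi(Z_c)=0$ and $-\pi(\Delta)>0$. Otherwise $\pi(Z_c)=i\zeta_c$ with $\zeta\ne0$, and $-\pi(\Delta)$ is a harmonic oscillator with lowest eigenvalue $\frac n2|\zeta|$.

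Hence $\pi(-L_0)$ and $\pi(-L_\pm)$ are strictly positive. That is, $-L_0$ and $-L_\pm$ are positive Rockland operators. Their transposes are $-L_0$ and $-L_\mp$. We use the following standard consequences, where $S^j_{loc}$ is the space of functions whose horizontal derivatives of order at most $j$ lie in $L^2_{loc}$.

* **(H1)** A distributional solution of $L_0h=0$ is smooth [HN].
* **(H2)** If $j\ge1$, $h\in S^j_{loc}$ and $L_\pm h\in S^{j-1}_{loc}$ for one of the signs, then $h\in S^{j+1}_{loc}$. This follows, after multiplying by a cutoff, because all positive Rockland operators define the same Sobolev spaces [FR, §4.4].
* **(H3)** A solution of $L_0h=0$ on $N$ with polynomial growth is a polynomial [Ge].

### Sobolev maps

A map $f$ belongs to $W^{1,p}_{loc}(U,N)$ if there is $g\in L^p_{loc}$ such that, for each 1-Lipschitz $\ell:N\to\mathbb R$, the function $\ell\circ f$ is in the horizontal Sobolev space $W^{1,p}_{loc}$ with $|\nabla(\ell\circ f)|\le g$. We use the following standard facts ([Pa], [HK]; see also [KMX1]).

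For $p>Q$, such a map has a continuous representative, which we always use, and it is Pansu differentiable almost everywhere. This means that
$$h^{x,\varepsilon}(y)=\delta_{1/\varepsilon}\big(f(x)^{-1}f(x\,\delta_\varepsilon y)\big)$$
converges locally uniformly, as $\varepsilon\to0$, to a graded endomorphism $D_Pf(x)=(A(x),C(x))$. We have $A\in L^p_{loc}$. Writing $f=(u,t)$ with values in $\mathfrak v\oplus\mathfrak z$, we have in distributions
$$Xu=AX,\qquad Xt=\tfrac12[u,Xu]\qquad(X\in\mathfrak v).\tag{5}$$
A quasiconformal homeomorphism lies in $W^{1,p}_{loc}$ for some $p>Q$, and its Pansu differential is invertible almost everywhere.

### Smooth contact vector fields

We also use the known infinitesimal theory.

**(T)** The smooth contact vector fields on a connected open subset of $N$ are the restrictions of one finite-dimensional Lie algebra $\mathfrak g=\bigoplus_{j\ge-2}\mathfrak g_j$ of polynomial vector fields, the Tanaka prolongation of $\mathfrak n$ ([Ta], [Re], [OW]). The subalgebra $\mathfrak g_-=\mathfrak g_{-2}\oplus\mathfrak g_{-1}$ consists of the right-invariant fields, and $\mathfrak g_0$ is the Lie algebra of $\operatorname{Aut}_{gr}(N)$. If $N$ has parabolic type, then $\mathfrak g$ is the simple algebra in (1). Otherwise $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0$ ([AS], [KS]).

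## 3. Closed forms attached to null vectors

Give covectors in $\mathfrak v^*$ weight 1 and covectors in $\mathfrak z^*$ weight 2. For a left-invariant form $\alpha$, define $f_P^*\alpha(x)=(D_Pf(x))^*\alpha$.

The next lemma is a special case of the pullback theorem of [KMX1]. We include their argument, which is short in step two.

**Lemma 2.** *Let $\alpha,\beta$ be closed left-invariant forms of pure weights $l$ and $Q-1-l$, whose degrees add up to $n+m-1$. If $f\in W^{1,p}_{loc}(U,N)$ with $p>Q$, then*
$$\int_U f_P^*\alpha\wedge d\varphi\wedge\beta=0\qquad\text{for all }\varphi\in C_c^\infty(U).$$

*Proof.* Let $\rho$ be a smooth even probability density supported in the unit ball. For a continuous map $h$ into $N=\mathfrak n$, define the smooth map
$$h_\varepsilon(x)=\int h(x\,\delta_\varepsilon y)\rho(y)\,dy.$$
Left translations and dilations of the target are affine transformations of the vector space $\mathfrak n$, so they commute with this averaging. Hence averaging fixes graded endomorphisms, and
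$$(h^{x,\varepsilon})_1(y)=\delta_{1/\varepsilon}\big(f(x)^{-1}f_\varepsilon(x\,\delta_\varepsilon y)\big).$$
It follows that the weight $j$ part of $f_\varepsilon^*\alpha(x)$ is $\varepsilon^{l-j}$ times the weight $j$ part of $((h^{x,\varepsilon})_1^*\alpha)(e)$. Only $j=l$ and $j=l-1$ contribute to $f_\varepsilon^*\alpha\wedge d\varphi\wedge\beta$.

At a point of Pansu differentiability, $(h^{x,\varepsilon})_1\to D_Pf(x)$ in $C^1$ near $e$. Therefore
$$f_\varepsilon^*\alpha\wedge d\varphi\wedge\beta\longrightarrow f_P^*\alpha\wedge d\varphi\wedge\beta\quad\text{almost everywhere}.$$

For domination, put $M=\sup_{B(e,2)}d(e,h^{x,\varepsilon})$. Rescaling the target by $\delta_{1/M}$ shows that $|((h^{x,\varepsilon})_1^*\alpha)(e)|\le cM^l$. Fix $Q<r<p$. For $x\in\operatorname{supp}\varphi$ and small $\varepsilon$, Morrey's inequality gives
$$M\le c\,\big(\mathcal M(g^r)(x)\big)^{1/r},$$
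where $\mathcal M$ is the maximal operator and $g$ is cut off outside a compact neighbourhood of $\operatorname{supp}\varphi$. The right side is in $L^p$, and $l<p$.

By Stokes' theorem, $\int f_\varepsilon^*\alpha\wedge d\varphi\wedge\beta=0$. Dominated convergence finishes the proof. ∎

For $z\in\mathfrak z_{\mathbb C}$, let $\theta_z=\langle z,\cdot\rangle\in\mathfrak z_{\mathbb C}^*$ and $\omega_z=\langle J_z\,\cdot,\cdot\rangle\in\Lambda^2\mathfrak v_{\mathbb C}^*$, regarded as left-invariant forms. Then $d\theta_z=-\omega_z$, and all elements of $\Lambda\mathfrak v_{\mathbb C}^*$ are closed. Put $\tau=\theta_{e_1}\wedge\dots\wedge\theta_{e_m}$ and
$$\mathcal N=\{z\in\mathfrak z_{\mathbb C}:\langle z,z\rangle=0\}.$$
For $w,z\in\mathcal N$ and $X\in\mathfrak v$, define
$$\alpha_w=\iota_w\tau\wedge\omega_w^s,\qquad \beta_{z,X}=\theta_z\wedge\iota_X(\omega_z^s).$$
Their degrees add up to $n+m-1$. Their weights are
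$$q:=2s+2m-2\qquad\text{and}\qquad 2s+1=Q-1-q.$$

**Lemma 3.**

(a) *The forms $\alpha_w$ and $\beta_{z,X}$ are closed.*

(b) *There is a constant $c\ne0$ such that, for every smooth function $\varphi$,*
$$\alpha_w\wedge d\varphi\wedge\beta_{z,X}=c\,\langle w,z\rangle^s\,\langle\nabla\varphi,J_wJ_zX\rangle\,\mathrm{vol}.$$

(c) *If $C=\lambda^2R$, then $(A,C)^*\alpha_w=(\det R)\,\lambda^q\,\alpha_{R^{-1}w}$. If $C=0$, then $(A,C)^*\alpha_w=0$.*

*Proof.* (a) We may assume $w\neq0$. Since $J_w^2=0$, the rank of $\omega_w$ is at most $2s$. Hence
$$\omega_w^{s+1}=0\qquad(w\in\mathcal N).\tag{6}$$
This is an analogue of the Bogomolov–Verbitsky relation in hyperkähler geometry.

The tangent space of $\mathcal N$ at $w$ is $w^\perp$. Differentiating (6) gives $\omega_y\wedge\omega_w^s=0$ for all $y\in w^\perp$. Now $\iota_w\tau=\theta_{y_1}\wedge\dots\wedge\theta_{y_{m-1}}$ for a suitable basis $(y_i)$ of $w^\perp$. Thus $d\alpha_w=0$. Also,
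$$d\beta_{z,X}=-\omega_z\wedge\iota_X(\omega_z^s)=-\tfrac{s}{s+1}\,\iota_X(\omega_z^{s+1})=0.$$

(b) We have $\theta_z\wedge\iota_w\tau=\langle w,z\rangle\tau$. So only the horizontal part $\xi$ of $d\varphi$ contributes, and both sides vanish if $\langle w,z\rangle=0$. Assume $\langle w,z\rangle\ne0$.

Since $\det J_y=\langle y,y\rangle^{2s}$, the Pfaffian formula gives $\omega_y^{2s}=c_0\langle y,y\rangle^s\mathrm{vol}_{\mathfrak v}$ with $c_0\neq0$. Taking $y=w+z$ and using (6), we find
$$\omega_w^s\wedge\omega_z^s=c_1\langle w,z\rangle^s\,\mathrm{vol}_{\mathfrak v},\qquad c_1\ne0 .$$
By the Clifford relations, $X=X'+X''$ with
$$X'=-\frac{J_wJ_zX}{2\langle w,z\rangle}\in\ker J_w,\qquad X''=-\frac{J_zJ_wX}{2\langle w,z\rangle}\in\ker J_z .$$
Therefore
$$\omega_w^s\wedge\xi\wedge\iota_X(\omega_z^s)=\xi\wedge\iota_{X'}(\omega_w^s\wedge\omega_z^s)=c_1\langle w,z\rangle^s\,\xi(X')\,\mathrm{vol}_{\mathfrak v}.$$
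Multiplying by $\langle w,z\rangle\tau$ proves (b).

(c) We have $(A,C)^*\omega_w=\omega_{C^Tw}$. If $C$ is invertible, we also have $(A,C)^*\iota_w\tau=(\det C)\,\iota_{C^{-1}w}\tau$. Both claims follow. ∎

Part (c) shows that the pullback of $\alpha_w$ does not involve the $\operatorname{Aut}^0$ factor of the differential.

## 4. A linear equation for the conformal part

Let $f$ be as in Theorem A. Where $C(x)\ne0$, write $C(x)=\lambda(x)^2R(x)$ and define
$$\Phi(x)(w,z)=\det R(x)\,\lambda(x)^q\,\langle R(x)^{-1}w,z\rangle^{s+1},\qquad w\in\mathcal N,\quad z\in\mathfrak z_{\mathbb C}.$$
Where $C(x)=0$, put $\lambda(x)=0$ and $\Phi(x)=0$.

The map $\Phi$ takes values in the finite-dimensional space $\mathcal P$ of polynomial functions of bidegree $(s+1,s+1)$ on $\mathcal N\times\mathfrak z_{\mathbb C}$. It is locally integrable, because $\lambda\le\|A\|$ and $q<p$.

**Proposition 4.** *We have $L_0\Phi=0$ in distributions. If $m\ge4$, then $\Delta\Phi=0$.*

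*Proof.* Fix $w\in\mathcal N$. Write $F(x,z)=\Phi(x)(w,z)$ and $F_a=\partial F/\partial z_a$. We first show that
$$\sum_aJ_a\nabla F_a(\cdot,z)=0\qquad\text{for every }z\in\mathfrak z_{\mathbb C}.\tag{7}$$

Fix $\varphi\in C_c^\infty(U)$. On $\mathfrak v_{\mathbb C}$-valued polynomials in $z$, consider the operators
$$\mathcal D=\sum_aJ_a\frac{\partial}{\partial z_a},\qquad \Box=\sum_a\frac{\partial^2}{\partial z_a^2}=-\mathcal D^2 .$$
Put
$$H(z)=\int F(x,z)\nabla\varphi(x)\,dx,\qquad G(z)=\mathcal DH(z)=\sum_a\int F_a(x,z)J_a\nabla\varphi(x)\,dx .$$
Since $w'(x)=R(x)^{-1}w$ is null, we have $\Box H=0$. Hence $\mathcal DG=0$ and $\Box G=0$, and so
$$\Box\big(J_zG(z)\big)=2\mathcal DG+J_z\Box G=0.\tag{8}$$

For $z\in\mathcal N$ and $X\in\mathfrak v$, Lemmas 2 and 3 give
$$0=(s+1)\int_{\{C\neq0\}}(\det R)\,\lambda^q\,\langle w',z\rangle^s\,\langle\nabla\varphi,J_{w'}J_zX\rangle\,dx=\langle J_zG(z),X\rangle .$$
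Thus the polynomial $J_zG(z)$ vanishes on $\mathcal N$, so it is divisible by $\langle z,z\rangle$. By (8) it is harmonic, and a harmonic polynomial divisible by $\langle z,z\rangle$ is zero. Since $J_z$ is invertible off $\mathcal N$, we get $G=0$. This proves (7).

Now apply $\operatorname{div}\circ J_b$ to (7) and use (4). If $m\ge4$, the result is $\Delta F_b=0$.

If $m=3$, put $\mathbf F=(F_1,F_2,F_3)$. The result is then
$$\Delta\mathbf F=-\gamma\operatorname{curl}\mathbf F,$$
where the curl is formed with $Z_1,Z_2,Z_3$. This curl commutes with $\Delta$ and satisfies $\operatorname{curl}^3=-(\sum_c Z_c^2)\operatorname{curl}$. Therefore $\Delta^3\mathbf F=-\gamma^2(\sum_c Z_c^2)\Delta\mathbf F$, which says $L_0\mathbf F=0$.

In both cases the proposition follows from Euler's identity $(s+1)F=\sum_az_aF_a$. ∎

By (H1), $\Phi$ agrees almost everywhere with a smooth map, which we also call $\Phi$. Let $\Omega=\{\Phi\ne0\}$, an open subset of $U$.

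**Lemma 5.** *There is a Euclidean norm on $\mathcal P$ with $|\Phi|=\lambda^q$ almost everywhere. Near each point of $\Omega$ there is a smooth map $\widetilde R$ into $O(\mathfrak z)$ such that $R(x)\in\{\pm\widetilde R(x)\}$ almost everywhere.*

*Proof.* Let $O(\mathfrak z)$ act on $\mathcal P$ by $(T\cdot\Psi)(w,z)=(\det T)\Psi(w,T^{-1}z)$. Put $\Phi_0(w,z)=\langle w,z\rangle^{s+1}$, and choose an invariant Euclidean norm with $|\Phi_0|=1$. Where $C\neq0$ we have $\Phi=\lambda^q\,R^{-1}\cdot\Phi_0$ almost everywhere. This gives the first claim.

If $T$ fixes $\Phi_0$, then $\langle Tw,z\rangle^{s+1}=\pm\langle w,z\rangle^{s+1}$ for all $w\in\mathcal N$ and all $z$. So every nonzero null vector is an eigenvector of $T$. Since $m\ge3$, the cone $\mathcal N$ is irreducible and spans $\mathfrak z_{\mathbb C}$. Hence $T=\pm\mathrm{Id}$.

The orbit of $\Phi_0$ is therefore a compact submanifold, covered by $O(\mathfrak z)$ with fibres contained in pairs $\{\pm T\}$. On $\Omega$, the smooth map $\Phi/|\Phi|$ lies in this orbit almost everywhere, hence everywhere. Local lifts through the covering give $\widetilde R$. ∎

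## 5. Smoothness

**Proposition 6.** *The map $f$ is smooth on $\Omega$.*

*Proof.* Put $I=J_1J_2$ and $I'(x)=J_{R(x)e_1}J_{R(x)e_2}$. Both are complex structures on $\mathfrak v$. The sign ambiguity in Lemma 5 cancels in $I'$, so $I'$ has a smooth representative on $\Omega$.

By (3), $A=-I'AI$. By (5), this is the linear system
$$X_iu=-I'\,\big((IX_i)u\big),\qquad i=1,\dots,n,$$
where $IX_i$ is regarded as a left-invariant field. Formula (4) gives
$$\sum_iX_i(IX_i)=-\operatorname{div}(I\nabla\,\cdot\,)=-\gamma Z_3.$$
Applying $X_i$ to the system and summing over $i$, we obtain
$$\Delta u-\gamma I'Z_3u=-\sum_i(X_iI')\,\big((IX_i)u\big).$$

The complex structures on $\mathfrak v$ form a homogeneous space of $GL(\mathfrak v)$. So locally there is a smooth map $T$ into $GL(\mathfrak v)$ with $I'T=TI$. The function $v=T^{-1}u$ satisfies
$$\Delta v-\gamma IZ_3v=\sum_iB_iX_iv+B_0v$$
with smooth matrix coefficients $B_0,\dots,B_n$. On the $\pm i$ eigenspaces of $I$, the operator on the left is $L_\mp$.

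Initially $v\in S^1_{loc}$. If $v\in S^j_{loc}$, the right side lies in $S^{j-1}_{loc}$, and (H2) gives $v\in S^{j+1}_{loc}$. Hence $v$ and $u$ are smooth.

By (5), all $X_it$ are smooth. Each $Z_a$ is a combination of commutators of the $X_i$, so $t$ is smooth too. ∎

**Proposition 7.** *Either $\Omega=\emptyset$ or $\Omega=U$. In the second case $f$ is a smooth contact local diffeomorphism, and $\lambda^{-4}$ is the restriction of a polynomial on $N$.*

*Proof.* Let $\Omega_0$ be a component of $\Omega$. There $f$ is smooth and contact. In the left-invariant frame, $Df$ is block triangular with diagonal blocks $A$ and $C$. By continuity, $\lambda^q=|\Phi|>0$ everywhere on $\Omega_0$. So $f$ is a local diffeomorphism there, by Lemma 1.

The pullback $f^*Z_1$ is a contact vector field on $\Omega_0$, so it is polynomial by (T). Its $\mathfrak z$-component in the left-invariant frame is $C^{-1}e_1$. Hence $\lambda^{-4}=|C^{-1}e_1|^2$ is a polynomial on $\Omega_0$.

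It follows that $|\Phi|=\lambda^q$ is bounded away from zero on bounded subsets of $\Omega_0$. As $\Phi$ is continuous on $U$, the component $\Omega_0$ is closed in $U$. Therefore $\Omega_0=U$. ∎

## 6. Proofs of Theorem A and Corollary B

If $\Omega=\emptyset$, then $C=0$ almost everywhere, which is case 1. Assume $\Omega=U$.

By Proposition 7 and (T), pullback by $f$ is an injective homomorphism $\mathfrak g\to\mathfrak g$, hence an automorphism. Let $\sigma$ be its inverse. The identification of $f$ now follows the usual argument for smooth maps.

**Parabolic type.** Let $\mathfrak p_x\subset\mathfrak g$ be the subalgebra of fields vanishing at $x$. The map $x\mapsto\mathfrak p_x$ is the embedding of $N$ as the open Bruhat cell in the manifold of conjugates of the parabolic subalgebra $\mathfrak p_e$. Since $\sigma(\mathfrak p_x)=\mathfrak p_{f(x)}$, the map $f$ is the restriction of a Möbius transformation.

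**Non-parabolic type.** Here $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0$. Its nilradical has the form $\mathfrak g_-\oplus\mathfrak a$, where $\mathfrak a$ is an ideal of $\mathfrak g_0$ consisting of nilpotent endomorphisms of $\mathfrak n$.

Let $D\in\mathfrak a$. By Lemma 1, $D^T\in\mathfrak g_0$. So $[D,D^T]\in\mathfrak a$ is symmetric and nilpotent, hence zero. Then $D$ is normal and nilpotent, so $D=0$.

Thus $\mathfrak g_-$ is the nilradical, and $\sigma$ preserves it. In other words, $Df$ is a constant automorphism in the right-invariant frame. Since $U$ is connected, $f$ is a group automorphism followed by a right translation. After changing the automorphism by an inner one, we may use a left translation instead. The automorphism is then contact, hence graded. So $f$ is affine.

**The case $U=N$.** The polynomial $P=\lambda^{-4}$ is positive on $N$. Every positive polynomial satisfies $P(x)\ge c(1+|x|)^{-\kappa}$ for some $c,\kappa>0$ [Hö, Appendix A.2]. Thus $|\Phi|=P^{-q/4}$ has polynomial growth. By Proposition 4 and (H3), $\Phi$ is a polynomial.

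The polynomial identity $|\Phi|^4P^q=1$ shows that $|\Phi|$ is constant. So $\Phi$ is a bounded polynomial, hence constant. By Lemma 5 and continuity, $C$ is constant.

After composing with an affine map, we may assume $f(e)=e$, $A(e)=\mathrm{Id}$ and $C\equiv\mathrm{Id}$. Then $f^*Z_a-Z_a$ is a horizontal contact field. Such a field vanishes, because $[X,\mathfrak v]\neq0$ for every nonzero $X\in\mathfrak v$. Thus $Z_au=0$, and $u$ is a map $\mathfrak v\to\mathfrak v$ with derivative $A$.

By (3), $A$ commutes with $I=J_1J_2$ and $K=J_1J_3$. So the symmetric bilinear map $B=D^2u$ is linear for $I$ and $K$ in each argument, and
$$IK\,B(X,Y)=B(IX,KY)=KI\,B(X,Y).$$
Since $IK=-KI$, we get $B=0$. Hence $A\equiv\mathrm{Id}$, and (5) shows that $f$ is the identity. This proves Theorem A. ∎

**Proof of Corollary B.** A quasiconformal homeomorphism satisfies the hypothesis of Theorem A on each component of its domain. Its Pansu differential is invertible almost everywhere, so case 2 holds. This proves the corollary unless $N$ is quaternionic Heisenberg.

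For those groups the corollary is known. Quasiconformal maps are 1-quasiconformal, and global ones are affine [Pa]. They are smooth [CC], hence Möbius by the parabolic argument above.

Finally, smooth contact diffeomorphisms are locally bi-Lipschitz, and affine maps are bi-Lipschitz. ∎

## 7. Proof of Theorem C

We use the standard boundary correspondence (see [Pa], [Co], [LX]). The space $S$ is Gromov hyperbolic, and its boundary is the one-point compactification $N\cup\{\infty\}$. A quasi-isometry induces a boundary homeomorphism $f$, which restricts to a quasiconformal map
$$N\setminus\{f^{-1}(\infty)\}\longrightarrow N\setminus\{f(\infty)\}.$$
Two quasi-isometries have the same boundary map exactly when they are at bounded distance. Each affine map $f$ of $N$ is the boundary map of the bi-Lipschitz map $(x,r)\mapsto(f(x),r)$.

Since $S$ is not symmetric, $m\ge2$. Global quasiconformal maps of $N$ are affine, by Corollary B if $m\ge3$ and by [KMX1] if $m=2$. So it remains to show that every boundary map fixes $\infty$.

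Suppose that some boundary map moves $\infty$. Composing with translations on both sides, we obtain a boundary map $f$ that interchanges $e$ and $\infty$.

**The case $m=2$.** Here $N$ is a complex Heisenberg group, and $f$ is holomorphic or antiholomorphic on $N\setminus\{e\}$ by [KMX1]. By Hartogs' theorem it has a finite limit at $e$, a contradiction.

**The case $m\ge3$.** Apply Proposition 7 to $f$ on the connected set $N\setminus\{e\}$. It shows that $P=\lambda^{-4}$ is a polynomial, positive away from $e$.

Let $a\in\operatorname{Aut}_{gr}(N)$. The boundary map $b=faf^{-1}$ fixes $e$ and $\infty$, so it is a graded automorphism by Corollary B. The chain rule for $fa=bf$ gives
$$P\circ a=\chi(a)P\qquad\text{for some constant }\chi(a)>0.\tag{9}$$

Taking $a=\delta_2$ shows that $P$ is homogeneous for the dilations. Its degree is positive. Otherwise the absolute Jacobian $\lambda^Q$ of $f$ would be constant, whereas $f$ maps a punctured ball about $e$ onto a set of infinite volume. Hence $E=\{P\le1\}$ is a compact neighbourhood of $e$.

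Let $a\in\operatorname{Aut}^0$. By (9), $a(E)$ is a dilate of $E$. By Lemma 1, $a$ preserves volume, so $a(E)=E$. Thus $\operatorname{Aut}^0$ is compact.

On the other hand, $f$ is not affine, so $N$ has parabolic type by Theorem A. Since $S$ is not symmetric, the table in Section 1 leaves three possibilities:

* $m=3$ and $\operatorname{Aut}^0=Sp(k_+,k_-)$ with $k_+k_->0$;
* $m=4$ and $\operatorname{Aut}^0=GL(k,\mathbb H)$;
* $(n,m)=(16,8)$ and $\operatorname{Aut}^0=GL(1,\mathbb R)$.

None of these groups is compact. This contradiction proves Theorem C. ∎
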